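\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}^1}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{$N$-junctions with straight interfaces,\\ with and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the vector Allen--Cahn equation in the plane for a potential with finitely many nondegenerate zeros. For potentials invariant under the rotation group $C_N$ we construct an $N$-junction whose interface stays at bounded distance from $N$ rays and which converges along each ray to a single heteroclinic. No uniqueness or nondegeneracy of heteroclinics is assumed. We then remove the symmetry: every strictly minimizing cone with three or more rays is the blow-down of an entire minimizer with straight interfaces. An explicit four-well potential shows that this is false for cones that are only minimizing.
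\end{abstract}

\section{Introduction}
We study bounded entire solutions $u:\R^2\to\R^m$ of
\begin{equation}\label{eq}
\Delta u=W_u(u),
\end{equation}
under the following standing assumption.
\begin{description}
\item[H$_0$] $W\in C^2(\R^m)$ is nonnegative, the set $A=\{W=0\}$ is finite and nonempty, $W_{uu}$ is positive definite on $A$, and $W_u(u)\cdot u\geq0$ for $|u|\geq M$, for some $M>0$.
\end{description}
The points of $A$, the wells, represent the phases of a material, and a junction is a solution in which several phases meet. The energy is
\[J_\Omega(u)=\int_\Omega E(u),\qquad E(u)=\tfrac12|\nabla u|^2+W(u),\]
with the same notation in one variable. We call $u$ a \emph{minimizer in} an open set $O$ if $J_\Omega(u)\leq J_\Omega(u+\phi)$ for all bounded open $\Omega\subset O$ and all bounded $\phi\in H^1_0(\Omega)$. If $O=\R^2$ we just say \emph{minimizer}.

The cost of an interface is measured by the distance
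\[\sigma(p,q)=\inf\Big\{\int_0^1\sqrt{2W(v)}\,|v'|:\ v(0)=p,\ v(1)=q\Big\}.\]
A \emph{minimal connection} between distinct wells $a_\pm$ is a map $\bar u:\R\to\R^m$ with $\bar u(\pm\infty)=a_\pm$ and $J_\R(\bar u)=\sigma(a_-,a_+)$. Its \emph{center} is $\int y|\bar u'|^2dy/\int|\bar u'|^2dy$. Minimal connections exist if the pair $a_\pm$ is \emph{strict}, that is, if $\sigma(a_-,a_+)<\sigma(a_-,b)+\sigma(b,a_+)$ for every other well $b$. For $m\geq2$ they can be degenerate and need not be unique up to translation.

The first junctions were found for potentials invariant under a reflection group, see \cite{bgs} and the book \cite{afs}. Fusco \cite{f} dispensed with the reflections and assumed only H$_0$, with $W$ smooth, and
\begin{description}
\item[H$_1$] $m=2$, $W(\omega u)=W(u)$ where $\omega$ is the rotation through $2\pi/N$, $N\geq2$, and $A=\{a,\omega a,\dots,\omega^{N-1}a\}$ with $a\neq0$.
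\end{description}
He obtained an equivariant $N$-junction whose interface, at distance $r$ from the origin, lies within $Cr^{1/2}$ of $N$ rays.

Without symmetry, triple junctions are due to Alikakos and Geng \cite{ag1,ag2} and to Sandier and Sternberg \cite{ss}. Geng proved uniqueness of their blow-down \cite{g1}. Assuming that the minimal connections are unique and nondegenerate, he also proved that the interface stays at bounded distance from three rays and that the solution converges along them \cite{g2}. Recently Alikakos, Fusco and Geng \cite{afg} constructed four-junctions when adjacent wells are at distance $1$ and opposite wells at a common distance in $(\sqrt2,2)$, with convergence to the blow-down at the rate $R^{-1/12}$. They leave open general $N$-junctions, and also the borderline cones for which a calibration inequality becomes an equality.

Our first result is the sharp form of Theorems 1.1 and 1.2 of \cite{f}, under the same hypotheses.

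\begin{theorem}\label{T1}
Assume $\mathbf H_0$ and $\mathbf H_1$. Let $h\geq1$ be an integer and $\varrho$ the rotation through $\frac{2\pi}{hN}$. Then \eqref{eq} has a bounded solution $U$ with $U(\varrho x)=\omega U(x)$, minimizing with respect to compactly supported equivariant perturbations, such that:
\begin{enumerate}
\item[(i)] For some $k,K>0$, with $(r,\theta)$ the polar coordinates of $x$,
\[|U(x)-a|\leq Ke^{-kd(x,\partial S)},\qquad x\in S=\Big\{r>0,\ 0<\theta<\frac{2\pi}{hN}\Big\}.\]
\item[(ii)] There is a minimal connection $\bar u$ from $\omega^{-1}a$ to $a$, with center $0$, such that $U(x_1+s,x_2)\to\bar u(x_2)$ in $C^2_{\rm loc}$ as $s\to+\infty$.
\end{enumerate}
\end{theorem}
By (ii), the estimate in (i) is optimal except for the values of $k$ and $K$.

To remove the symmetry we need some terminology. A \emph{partition} is a map $\psi\in BV_{\rm loc}(\R^2;A)$. Its energy is the measure $\mu_\psi=\sigma(\psi^-,\psi^+)\Ha|_{\Gamma_\psi}$, where $\Gamma_\psi$ is the jump set and $\psi^\pm$ are the traces on it. A \emph{cone} is a partition $\chi$ whose jump set consists of $n\geq2$ rays from the origin. We number their unit directions $\tau_i$ counterclockwise, modulo $n$. We denote by $S_i$ the open sector between $\tau_{i-1}$ and $\tau_i$, by $b_i$ the value of $\chi$ in $S_i$, and set
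\[\sigma_i=\sigma(b_i,b_{i+1}),\qquad\Theta=\sum_i\sigma_i,\qquad\nu_i=\tau_i^\perp,\]
where $\perp$ is the rotation through $\pi/2$. Let $\Gamma_\psi^*$ be the part of $\Gamma_\psi$ where $\{\psi^-,\psi^+\}$ is not one of the pairs $\{b_i,b_{i+1}\}$. Consider the inequality
\begin{equation}\label{strict}
\mu_\psi(B)\geq\mu_\chi(B)+\eta\,\Ha(\Gamma^*_\psi),
\end{equation}
for all discs $B$ and all partitions $\psi$ equal to $\chi$ outside a compact subset of $B$. The cone is \emph{minimizing} if this holds with $\eta=0$, and \emph{strictly minimizing} if it holds with some $\eta>0$. It is the \emph{blow-down} of $u$ if $u(R\,\cdot)\to\chi$ in $L^1_{\rm loc}$ as $R\to\infty$. Only minimizing cones can be blow-downs of minimizers. In the other direction we prove

\begin{theorem}\label{T2}
Assume $\mathbf H_0$ and let $\chi$ be a strictly minimizing cone with $n\geq3$ rays. Then there are a bounded minimizer $U$ and $k,K>0$ such that
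\[|U(x)-b_i|\leq Ke^{-kd(x,\partial S_i)},\qquad x\in S_i,\quad i=1,\dots,n.\]
If $m\leq2$ or $W$ is real analytic, $U$ converges along each ray to a minimal connection.
\end{theorem}

When $\chi$ takes every value in $A$ the hypothesis is explicit (Remark \ref{cal}). It says that the vectors $\sigma_i\nu_i$ are the sides $p_{i+1}-p_i$ of a closed polygon whose diagonals satisfy $|p_i-p_l|<\sigma(b_i,b_l)$. Triangles give the triple junctions of \cite{ag1,ag2,ss}, and the four-junctions of \cite{afg} come from rhombi. The word ``strictly'' cannot be deleted:

\begin{theorem}\label{T3}
The potential
\begin{equation}\label{Wex}
W(u)=\tfrac12(1-u_1^2)^2+(1+u_1^2)u_2^2-\tfrac{8}{3\sqrt3}|u_2|^3+\tfrac12u_2^4
\end{equation}
satisfies $\mathbf H_0$ with $A=\{(\pm1,0),(0,\pm\sqrt3)\}$. The cone $\chi=\nabla\max\{|x_1|,\sqrt3|x_2|\}$ is minimizing and each of its four rays separates a strict pair, but $\chi$ is not the blow-down of any bounded minimizer.
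\end{theorem}

The three results rest on the following description at infinity, which covers minimizers and equivariant minimizers alike.

\begin{theorem}\label{T4}
Assume $\mathbf H_0$. Let $u$ be a bounded nonconstant entire solution of \eqref{eq} which, for some $\alpha>0$, is a minimizer in every open sector with vertex $0$ and opening $\alpha$.
\begin{enumerate}
\item[(i)] $u$ has a blow-down $\chi$, which is a cone. If $u$ is a minimizer, $\chi$ is minimizing.
\item[(ii)] If the pairs $b_i,b_{i+1}$ are strict, then $|u(x)-b_i|\leq Ke^{-kd(x,\partial S_i)}$ in $S_i$ for some $k,K>0$. Moreover there are numbers $y_i$ with $\sum_i\sigma_iy_i=0$ such that every $C^2_{\rm loc}$ limit of $u(\cdot+s\tau_i)$, $s\to+\infty$, has the form $\bar u(x\cdot\nu_i)$, with $\bar u$ a minimal connection from $b_i$ to $b_{i+1}$ of center $y_i$.
\item[(iii)] If in addition $m\leq2$ or $W$ is real analytic, this limit is unique for each $i$.
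\end{enumerate}
\end{theorem}
This extends the main results of \cite{g1,g2} to any number of wells and removes the uniqueness and nondegeneracy of the connections. We do not decide whether (iii) holds for nonanalytic $W$ when $m\geq3$. Nor do we decide which borderline cones are blow-downs; the distances between the wells of \eqref{Wex} are not of the special form considered in \cite{afg}.

Here are the main ideas. The force and the torque transmitted along an interface are conserved up to exponentially small errors. For the scalar equation such identities were used by Gui \cite{gui} and in \cite{dkp}. The force fixes the direction of the interface. The torque fixes its position without any linearization, which is why nondegeneracy is not needed. For (iii) we adapt the method of {\L}ojasiewicz and Simon \cite{s1}. When $m=2$ a dimension count, in the spirit of \cite{hr}, replaces analyticity. The construction in Theorem \ref{T1} follows the energy bounds of \cite{f}. For Theorem \ref{T2} we must, as in \cite{afg}, follow the junction from large scales to small ones; we do this by compactness, looking at the smallest scale at which all the phases are in place.

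Section \ref{S2} contains the basic lemmas. The three parts of Theorem \ref{T4} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

\section{Basic lemmas}\label{S2}
We enlarge $M$ so that $B_M$ contains $A$ and the range of the solution under study. Radial projection onto $\bar B_M$ does not increase the energy, so the minimizers we construct can be taken with values in $\bar B_M$. Bounded entire solutions are bounded in $C^{2,1/2}$. The letters $c,C$ denote positive constants that may change from line to line. For $p,q$ in a bounded set and $a\in A$,
\begin{equation}\label{quad}
\begin{gathered}
c\,d(p,A)^2\leq W(p)\leq C\big(W(q)+|p-q|^2\big),\\
c|p-a|^2\leq\sigma(p,a)\leq C|p-a|^2.
\end{gathered}
\end{equation}
Moreover, in one variable,
\begin{equation}\label{1d}
J_{(s,t)}(v)\geq\sigma(v(s),v(t)).
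\end{equation}
We fix $\delta>0$ such that the balls $B_{3\delta}(a)$, $a\in A$, are disjoint and $W$ is uniformly convex on each of them. The first lemma is standard; the truncation in its proof is that of \cite{af}.

\begin{lemma}\label{clear}
There is $\eps_1>0$ such that the following hold for $l\geq1$ and $|u|\leq M$.
\begin{enumerate}
\item[(i)] If $u$ solves \eqref{eq} and $|u-a|\leq\delta$ in $B_l(x)$, $a\in A$, then $|u-a|+|\nabla u|+|\nabla^2u|\leq Ce^{-cl}$ at $x$.
\item[(ii)] If $u$ is a minimizer in $B_{2l}(x)$ and $J_{B_{2l}(x)}(u)\leq\eps_1l$, then $|u-a|\leq\delta$ in $B_l(x)$ for some $a\in A$.
\end{enumerate}
Statement (ii) and the bound on $|u(x)-a|$ in (i) also hold for a continuous $u\in H^1_{\rm loc}$ that is a minimizer in a disc $B$ and equals a fixed well on $B_{2l}(x)\setminus B$.
\end{lemma}
\begin{proof}
1. In (i) we have $\Delta|u-a|^2\geq c|u-a|^2$. Comparison with a radial solution and interior estimates give the claim.

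2. In (ii), some circle $\partial B_r(x)$, $l<r<2l$, carries energy at most $\eps_1$. If $\eps_1$ is small, \eqref{quad} and \eqref{1d} give a well $a$ with $q=|u-a|\leq\delta$ on this circle. In $B_r(x)$ replace $q$ by $\min\{q,(2\delta-q)^+\}$, keeping the direction of $u-a$. This increases neither $|\nabla u|$ nor $W(u)$, and it strictly decreases $W(u)$ on the open set $\{\delta<q<2\delta\}$. That set is therefore empty, and $q\leq\delta$ in $B_r(x)$.

3. For the last statement, make the comparison of Step 1 in $B_l(x)\cap B$. In Step 2, if $B_r(x)\not\subset B$ then $\partial B_r(x)\not\subset B$. Hence $a$ is the given well, and the truncation does not change $u$ outside $B$.
\end{proof}

\begin{lemma}\label{layer}
Let $a_\pm$ be a strict pair and $\sigma_0=\sigma(a_-,a_+)$. There are $\eps_0,L>0$ such that, if $v:\R\to\bar B_M$ satisfies $v(\pm\infty)=a_\pm$ and $\eps=J_\R(v)-\sigma_0\leq\eps_0$, then for some $Y\in\R$
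\begin{align}
&|v(y)-a_\pm|\leq\delta\quad\text{for }\pm(y-Y)\geq L,\label{lay1}\\
&J_{\{|y-Y|>t\}}(v)\leq2\eps+Ce^{-ct}\quad\text{for }t\geq0.\label{lay2}
\end{align}
\end{lemma}
\begin{proof}
1. Take $\eps_0$ so small that $\sigma(p,a_\pm)\leq2\eps_0$ implies $|p-a_\pm|\leq\delta$, and that $\sigma(a_-,b)+\sigma(b,a_+)>\sigma_0+3\eps_0$ for the other wells $b$. Let $Y$ be the last point where $\sigma(v,a_-)\leq\eps_0$, and $Y'$ the first point after $Y$ where $\sigma(v,a_+)\leq\eps_0$. By \eqref{1d}, each of $(-\infty,Y)$ and $(Y',\infty)$ carries energy at most $2\eps_0$. So $v$ is within $\delta$ of $a_-$ on the first interval and of $a_+$ on the second. On $(Y,Y')$ we have $\sigma(v,b)>\eps_0$ for all $b\in A$, hence $W(v)\geq c$. Thus $Y'-Y\leq L$.

2. For $t\geq Y+L$ let $G(t)=J_{(t,\infty)}(v)$. By \eqref{quad} and \eqref{1d}, $J_{(-\infty,t)}(v)\geq\sigma_0-CW(v(t))$. Hence $G\leq\eps-CG'$, which gives $G(t)\leq\eps+Ce^{-c(t-Y)}$. The other tail is treated in the same way.
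\end{proof}

By reparametrization, the infimum of $J_\R$ among maps joining $a_-$ to $a_+$ is $\sigma_0$. So \eqref{lay1} and the direct method yield a minimal connection $\bar u$ for every strict pair. It satisfies $|\bar u'|^2=2W(\bar u)$ and converges exponentially at $\pm\infty$.

Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. Let $\chi$ be a cone whose pairs $b_i,b_{i+1}$ are strict, let $\bar u_i$ be minimal connections for them, and let $\gamma>0$ be small. For large $|x|$ we define a test map by
\begin{equation}\label{test}
u^\chi=\chi+\zeta(|y|-\gamma s)\big(\bar u_i(y)-\chi\big)\quad\text{in }\{|y|<2\gamma s\},\qquad s=x\cdot\tau_i,\ y=x\cdot\nu_i,
\end{equation}
and by $u^\chi=\chi$ outside these $n$ sectors. We extend it to $\R^2$ with a radial cut-off. The energy density is exponentially small in the layers $\gamma s\leq|y|\leq\gamma s+1$. Therefore, for every bounded open $\Omega\ni0$,
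\begin{equation}\label{UB}
J_\Omega(u^\chi)\leq\sum_i\sigma_i\sup_{x\in\Omega}x\cdot\tau_i+C.
\end{equation}

Finally we recall Baldo's theorem \cite{b}, in its form without volume constraint. Let $R_j\to\infty$. To maps $u_j$ with values in $\bar B_M$ associate the \emph{rescaled energies} $\mu_j(\Omega)=R_j^{-1}J_{R_j\Omega}(u_j)$.
\begin{description}
\item[(B1)] If the $\mu_j$ are locally bounded then, along a subsequence, $u_j(R_j\cdot)$ converges in $L^1_{\rm loc}$ to a partition $\psi$, and $\mu_j\rightharpoonup\mu\geq\mu_\psi$.
\item[(B2)] For each partition $\psi$ and disc $B$ there are $u_j$ with $u_j(R_j\cdot)\to\psi$ in $L^1(B)$ and $\mu_j(B)\to\mu_\psi(B)$.
\end{description}

\section{The blow-down of $u$}\label{S3}
In Sections \ref{S3}--\ref{S5}, $u$ is as in Theorem \ref{T4}. The stress tensor of a $C^2$ map $v$ is the symmetric matrix $T(v)$ given by
\begin{equation}\label{T}
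T_{il}=E(v)\delta_{il}-\partial_iv\cdot\partial_lv,\qquad\text{and}\qquad\sum_l\partial_lT_{il}=\partial_iv\cdot\big(W_u(v)-\Delta v\big).
\end{equation}
For minimizers with three wells, the next lemma is proved in \cite{ss} by a different method.

\begin{lemma}\label{cone}
The limit $\Theta=\lim_{R\to\infty}J_{B_R}(u)/R$ exists and is positive. Every sequence $R_j\to\infty$ has a subsequence along which $u(R_j\cdot)\to\chi$ in $L^1_{\rm loc}$ and $\mu_j\rightharpoonup\mu_\chi$, where $\chi$ is a cone with $\sum_i\sigma_i=\Theta$. If $u$ is a minimizer, $\chi$ is minimizing.
\end{lemma}
\begin{proof}
1. In a disc of radius $l\geq1$ where $u$ is a minimizer, its energy is at most $Cl$: compare with a map that equals a well except in a boundary layer of width one. Covering dyadic annuli by such discs gives $J_{B_R}(u)\leq CR$. So (B1) provides limits $\chi$ and $\mu\geq\mu_\chi$, with $\mu(B_r)\leq Cr$.

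2. Let $B$ be a disc contained in a sector of opening $\alpha$, or any disc if $u$ is a minimizer. Let the partition $\psi$ equal $\chi$ outside a smaller concentric disc $B'$, and let $w_j$ be given by (B2) for $\psi$. The integral of $E(u)+E(w_j)+|u-w_j|^2$ over $R_j(B\setminus B')$ is $o(R_j^2)$. Hence it is $o(R_j)$ on some concentric annulus of width one in this set. By \eqref{quad}, linear interpolation from $w_j$ to $u$ across this annulus costs $o(R_j)$. Minimality gives $\mu(B')\leq\mu_\psi(B)$, and letting $B'\uparrow B$ we get $\mu(B)\leq\mu_\psi(B)$. Therefore $\mu=\mu_\chi$, and $\chi$ is minimizing in $B$.

3. By a partition of unity, the first variation of $\mu_\chi$ vanishes in $\R^2\setminus\{0\}$. Since $\mu_\chi(B_r)\leq Cr$, it also vanishes on compactly supported fields $\phi(|x|)x$. This yields the monotonicity formula \cite[\S17]{s2}: with $\nu$ the normal to $\Gamma_\chi$,
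\[\frac{\mu_\chi(B_r)}{r}-\frac{\mu_\chi(B_t)}{t}=\int_{B_r\setminus B_t}\frac{(x\cdot\nu)^2}{|x|^3}\,d\mu_\chi,\qquad0<t<r.\]
If $\mu_\chi(B_r)/r$ is constant on an interval, then on the corresponding annulus $\chi$ does not depend on $|x|$ and has finitely many jumps in the angle. The constant then belongs to the countable set $\mathcal D$ of finite sums of distances between wells.

4. Suppose that $\Theta(R)=J_{B_R}(u)/R$ has no limit. Choose $\beta'<\beta$ strictly between its lower and upper limits, with $\beta\notin\mathcal D$. There are $R_j'>R_j\to\infty$ with $\Theta(R_j)=\beta$, $\Theta(R_j')=\beta'$ and $\Theta(R)\leq\beta$ in between. Note that $R_j'/R_j\geq\beta/\beta'$. A limit $\chi$ along $R_j$ has $\mu_\chi(\bar B_1)\geq\beta$, and $\mu_\chi(B_r)\leq\beta r$ for $1<r<\beta/\beta'$. By monotonicity the last inequality is an equality, so $\beta\in\mathcal D$, a contradiction.

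5. Thus $\Theta$ exists, and every limit $\chi$ has $\mu_\chi(B_r)=\Theta r$ and is homogeneous. If $\Theta=0$, Lemma \ref{clear} gives $E(u)\leq Ce^{-c|x|}$. Integrating $\Div(T(u)x)=2W(u)$ we then find $W(u)\equiv0$, so $u$ is constant, which is excluded.
\end{proof}

For an arc $\Lambda$ of the unit circle define the force
\[\Phi(\Lambda,R)=\int_{R\Lambda}T(u)\frac{x}{|x|}\,d\Ha.\]

\begin{lemma}\label{flux}
Let $R_j$ and $\chi$ be as in Lemma \ref{cone}. If no $\tau_i$ is an endpoint of $\Lambda$, then $\Phi(\Lambda,R_j)\to\sum_{\tau_i\in\Lambda}\sigma_i\tau_i$.
\end{lemma}
\begin{proof}
By Lemma \ref{clear}, $u(R_jx)-\chi(x)$ and $(\nabla u)(R_jx)$ are exponentially small in $R_j$ on compact sets that avoid the rays. Use the coordinates $(s,y)$ of \eqref{test} and let $Q_j=(R_j,2R_j)\times(-\gamma R_j,\gamma R_j)$. Then $J_{Q_j}(u)=\sigma_iR_j+o(R_j)$. By \eqref{1d}, $\int(\frac12|u_y|^2+W(u))dy\geq\sigma_i-o(1)$ on each cross-section of $Q_j$. Hence $\int_{Q_j}|u_s|^2=o(R_j)$, and so $\int_{Q_j}|u_s\cdot u_y|=o(R_j)$. It follows that
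\begin{equation}\label{avg}
\frac1{R_j}\int_{Q_j}T(u)\tau_i\to\sigma_i\tau_i.
\end{equation}
Since $\Div T(u)=0$, the flux through each cross-section differs by $o(1)$ from the flux through an arc of $\partial B_{R_j}$ of small fixed angle around $R_j\tau_i$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4} (i)]
1. Fix $R_j$ and $\chi$ as in Lemma \ref{cone}. Let $\Lambda_i$ be disjoint closed arcs of length $4\beta$ centered at the $\tau_i$. Let $\chi'$ be any cone with the same $\Theta$ and with $\|\chi'-\chi\|_{L^1(B_1)}\leq\lambda$. If $\lambda$ is small, $\chi'$ takes both values $b_i$ and $b_{i+1}$ within the angle $\beta$ of $\tau_i$. By the triangle inequality, its rays within that angle have total weight at least $\sigma_i$. As $\sum\sigma_i=\Theta$, this weight is exactly $\sigma_i$ and $\chi'$ has no other rays.

2. Suppose that $d(R)=\|u(R\,\cdot)-\chi\|_{L^1(B_1)}$ does not tend to $0$. For some small $\lambda>0$ there are $R_j'>R_j$ with $d\leq\lambda$ on $[R_j,R_j']$ and $d(R_j')=\lambda$. Step 1 applies to every limit along radii in these intervals. Hence, if $z$ is an endpoint of $\Lambda_i$, the energy of $u$ in $B_{\beta R/2}(Rz)$ is $o(R)$, uniformly for $R\in[R_j,R_j']$. Lemma \ref{clear} gives $|T(u)(Rz)|\leq Ce^{-cR}$ for these $R$, and the divergence theorem gives
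\[\Phi(\Lambda_i,R_j')-\Phi(\Lambda_i,R_j)\to0.\]

3. Let $\chi'$ be a limit along $R_j'$. By Lemma \ref{flux} and Step 1, the weights $\sigma'$ and directions $\tau'$ of its rays through $\Lambda_i$ satisfy $\sum\sigma'\tau'=\sigma_i\tau_i$ and $\sum\sigma'=\sigma_i$. This forces $\tau'=\tau_i$. Thus $\chi'=\chi$, in contradiction with $d(R_j')=\lambda$.
\end{proof}

By Lemma \ref{clear} we now have, in every closed sector that contains no ray of $\chi$,
\begin{equation}\label{away}
|u-\chi|+|\nabla u|+|\nabla^2u|\leq Ce^{-c|x|}.
\end{equation}

\section{The pointwise estimate}\label{S4}
Assume that the pairs $b_i,b_{i+1}$ are strict. Fix $i$, write $a_-=b_i$, $a_+=b_{i+1}$, $\sigma_0=\sigma_i$, and use the coordinates $(s,y)$ of \eqref{test}. Take $\gamma$ so small that $u$ is a minimizer in $\{|y|<3\gamma s\}$ and this sector contains no other ray. For $s\geq s_0$, with $s_0$ large, set
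\[v=a_\pm+\zeta(|y|-\gamma s)(u-a_\pm),\qquad\pm y\geq0.\]
Then $g=\Delta v-W_u(v)$ is supported in $\gamma s\leq|y|\leq\gamma s+1$, and $|g|+|\nabla g|\leq Ce^{-cs}$ by \eqref{away}. We write $v(s)=v(s,\cdot)$ and define the excess
\[\eps(s)=\tfrac12\|v_s(s)\|_{L^2}^2+J_\R(v(s))-\sigma_0,\qquad\mathcal E(R)=\int_{s_0}^R\eps(s)\,ds.\]
We have $\eps\geq\frac12\|v_s\|_{L^2}^2$, and $\mathcal E(R)=o(R)$ because the rescaled energies converge to $\mu_\chi$.

\begin{lemma}\label{cons}
With $T=T(v)$ let $H=\int_\R T_{ss}\,dy$, $P=\int_\R T_{sy}\,dy$ and $I=\int_\R y\,T_{ss}\,dy$. There is $y_i\in\R$ such that
\[|H(s)-\sigma_0|+|P(s)|+|I(s)-\sigma_0y_i|\leq Ce^{-cs}.\]
\end{lemma}
\begin{proof}
By \eqref{T} and an integration in $y$, the functions $H'$, $P'$ and $I'-P$ are $O(e^{-cs})$. By \eqref{avg} the limits of $H$ and $P$ are $\sigma_0$ and $0$. Hence $P$, and with it $I'$, is $O(e^{-cs})$.
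\end{proof}

\begin{lemma}\label{comp}
Let $s_0\leq s_1<s_2$ and let $w$ be a Lipschitz map on $[s_1,s_2]\times\R$ that equals $v$ for $s=s_1,s_2$. Assume $|w|+|\nabla w|\leq C$, and $|w-a_\pm|\leq Ce^{-cs}$ for $\pm y\geq\gamma s-1$. Then, with $c',C'>0$ independent of $s_1,s_2$,
\[\int_{s_1}^{s_2}\eps\,ds\leq\int_{s_1}^{s_2}\Big(\tfrac12\|w_s\|_{L^2}^2+J_\R(w(s))-\sigma_0\Big)ds+C'e^{-c's_1}.\]
\end{lemma}
\begin{proof}
On the trapezoid $\{s_1<s<s_2,\ |y|<\gamma s\}$, where $v=u$, compare $u$ with $\tilde w=u+\zeta(|y|-\gamma s+1)(w-u)$. The maps $\tilde w$ and $w$ differ there only in two layers of width one, in which $E(\tilde w)\leq E(w)+C'e^{-c's}$. Outside the trapezoid, $E(v)$ is exponentially small and supported in two such layers.
\end{proof}

\begin{lemma}\label{finite}
$\int_{s_0}^\infty\eps\,ds<\infty$, and $\eps(s)\to0$ as $s\to\infty$.
\end{lemma}
\begin{proof}
1. If $\eps(s)\leq\eps_0$, let $Y=Y(s)$ be given by Lemma \ref{layer}. By \eqref{away}, $|Y|\leq\frac12\gamma s+L\leq\frac23\gamma s$. Since $|T_{ss}|\leq E(v)$,
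\begin{equation}\label{mom}
|I-YH|\leq\int_\R|y-Y|E(v)\,dy=\int_0^{3\gamma s}\!\!\int_{|y-Y|>t}E(v)\,dy\,dt.
\end{equation}
By \eqref{lay2} the inner integral is at most $2\eps(s)+Ce^{-ct}$. Lemma \ref{cons} then gives
\begin{equation}\label{Yb}
|Y(s)|\leq C+Cs\,\eps(s).
\end{equation}

2. For large $R$ pick $s_2\in[R,2R]$ with $\eps(s_2)\leq\mathcal E(2R)/R\leq\eps_0$, and let $Y=Y(s_2)$. Fix a minimal connection $\bar u$. Set $w=\bar u(y-sY/s_2)$ for $s_0+1\leq s\leq s_2-1$, and interpolate linearly to $v(s_0)$ and $v(s_2)$ in the two remaining unit strips. By \eqref{quad} and \eqref{lay1}, $\|v(s_2)-\bar u(\cdot-Y)\|_{H^1}\leq C$, so these strips carry bounded energy. Lemma \ref{comp}, \eqref{Yb} and $\mathcal E(R)=o(R)$ yield, for large $R$,
\[\mathcal E(R)\leq C+C\frac{Y^2}{R}\leq C+C\frac{\mathcal E(2R)^2}{R}\leq C+\frac14\mathcal E(2R).\]
Iterating, $\mathcal E(R)\leq\frac43C+4^{-j}\mathcal E(2^jR)$, and the last term tends to $0$ as $j\to\infty$.

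3. In particular $v_s\in L^2(\{s>s_0\})$. Since $\Delta v_s=W_{uu}(v)v_s+g_s$, we get $v_s\in H^1(\{s>s_0+1\})$, and so $\|v_s(s)\|_{L^2}\to0$. Finally $\eps=H-\sigma_0+\|v_s\|_{L^2}^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4} (ii)]
1. Now $Y(s)$ is defined for all large $s$. If $|s-s'|\leq1$ then $\|v(s)-v(s')\|_{L^2}\leq C$, while $|v(s)-v(s')|\geq\delta$ on a set of measure at least $|Y(s)-Y(s')|-2L$. Hence $|Y(s)-Y(s')|\leq C(1+|s-s'|)$ for all large $s,s'$.

Let $|y|\leq\gamma s+1$ and let $d=\pm(y-Y(s))$ be large. For small $c$, the disc of radius $cd$ about $(s,y)$ consists of points $(s',y')$ with $|y'|\leq2\gamma s'$ and $\pm(y'-Y(s'))\geq L$. There $|u-a_\pm|\leq\delta$, by \eqref{lay1} and \eqref{away}. Lemma \ref{clear} (i) gives
\begin{equation}\label{dec}
|v-a_\pm|+|\nabla v|+|\nabla^2v|\leq Ce^{-c|y-Y(s)|},\qquad\pm(y-Y(s))\geq0.
\end{equation}

2. By \eqref{dec} the right side of \eqref{mom} is bounded, so $Y(s)$ is bounded. This holds for every ray. With \eqref{away} it shows that $|u-b_i|\leq\delta$ at all $x\in S_i$ with $d(x,\partial S_i)\geq C$. Lemma \ref{clear} (i) yields the exponential estimate.

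3. By \eqref{dec}, $v(s)-\bar u$ is bounded in $H^2$ and precompact in $H^1$. The set $\mathcal K$ of $H^1$ limits of $v(s)$, $s\to\infty$, is therefore nonempty, compact and connected. By Lemma \ref{finite} it consists of minimal connections, and the limits of $u(\cdot+s\tau_i)$ are the maps $q(y)$, $q\in\mathcal K$. Passing to the limit in $I$ gives $\int y|q'|^2dy=\sigma_0y_i$. So each $q\in\mathcal K$ has center $y_i$.

4. The field $T(u)x^\perp$ is divergence free. Take the closed curve made of the segments $\{s=R,\ |y|\leq\gamma R\}$, one for each ray, and of the circular arcs joining them. The flux through the arcs tends to $0$ by \eqref{away}. The flux through the $i$-th segment is $RP(R)-I(R)+o(1)\to-\sigma_iy_i$. Hence $\sum\sigma_iy_i=0$.
\end{proof}

\section{Convergence to a single connection}\label{S5}
We use two classical facts about a real analytic function $f\geq0$ defined near $0\in\R^d$, with $f(0)=0$; see \cite[\S\S2, 6]{bm}. First, $f^{1-\vartheta}\leq C|\nabla f|$ near $0$ for some $\vartheta\in(0,\frac12]$. Consequently the line of steepest descent from a small $\xi$ has length at most $Cf(\xi)^\vartheta$ and ends in $\{f=0\}$. Second, every small zero of $f$ is joined to $0$ by a rectifiable curve of zeros, inside a prescribed neighborhood of $0$. Both facts are trivial if $f\equiv0$, which is the only case needed for $m\leq2$.

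\begin{proof}[Proof of Theorem \ref{T4} (iii)]
We suppose that $\mathcal K$ has more than one point.

1. For $\bar u\in\mathcal K$, the operator $-\frac{d^2}{dy^2}+W_{uu}(\bar u):H^2\to L^2$ is self-adjoint, nonnegative and Fredholm. Its kernel $Z$ consists of exponentially decaying maps. We have $\dim Z\leq m$, because the Wronskian of any two of them vanishes. The implicit function theorem gives a $C^1$ family $q_\xi$, for small $\xi\in Z$, with
\[q_0=\bar u,\qquad q_\xi-\bar u-\xi\in H^2\cap Z^\perp,\qquad q_\xi''-W_u(q_\xi)\in Z.\]
By the last relation and the comparison argument of Lemma \ref{clear} (i), the $q_\xi$ tend to $a_\pm$ at a uniform exponential rate. Set $f(\xi)=J_\R(q_\xi)-\sigma_0\geq0$.

A map $H^1$-close to $\bar u$ can be written as $q_\xi+\phi$ with $\phi\perp Z$; here $\xi$ is the $L^2$ projection on $Z$ of its difference from $\bar u$. The first variation of $J_\R$ at $q_\xi$ vanishes on $Z^\perp$, and the second variation is coercive there. Hence
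\begin{equation}\label{LS}
f(\xi)+c\|\phi\|_{H^1}^2\leq J_\R(q_\xi+\phi)-\sigma_0\leq f(\xi)+C\|\phi\|_{H^1}^2.
\end{equation}
In particular the minimal connections near $\bar u$ are the $q_\xi$ with $f(\xi)=0$.

2. We can choose $\bar u\in\mathcal K$ so that $f$ is analytic near $0$. If $W$ is analytic, any $\bar u$ will do, by the analytic implicit function theorem.

Let $m\leq2$. To $q\in\mathcal K$ associate the point where it first meets $\partial B_\delta(a_-)$. Until $q$ leaves $B_{3\delta}(a_-)$ the function $|q-a_-|^2$ is convex. So the crossing is transversal and the point depends continuously on $q$. Suppose that $q,\tilde q$ give the same point, and translate them so that they reach it at $y=0$. Then $|q-\tilde q|^2$ is convex on $(-\infty,0]$ and vanishes at both ends. So $q$ and $\tilde q$ are translates of each other, and they are equal because they have the same center. Thus $\mathcal K$ is homeomorphic to a connected subset of $\partial B_\delta(a_-)$.

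It follows that $m=2$ and that $\mathcal K$ contains an open arc $\mathcal A$. Take $\bar u\in\mathcal A$. The map $(q,t)\mapsto q(\cdot+t)$ is continuous on $\mathcal A\times\R$, and it is injective, again because of the common center. Near $(\bar u,0)$ it gives a continuous injection of a two-dimensional disc into $\{f=0\}\subset Z$. Since $\dim Z\leq2$, invariance of domain shows that $f\equiv0$ near $0$.

3. Let $s_1$ be large and let $v(s_1)=q_\xi+\phi$ lie in a small fixed $H^1$ neighborhood $\mathcal O$ of $\bar u$. We apply Lemma \ref{comp} to the path $w(s)$ made of the following pieces.
\begin{enumerate}
\item[(a)] Go linearly from $v(s_1)$ to $q_\xi$ in unit time. By \eqref{LS} the excess is at most $C\eps(s_1)$.
\item[(b)] If $f(\xi)>0$, move the parameter along the line of steepest descent at the constant speed $f(\xi)^{1/2}$. The excess is at most $Cf(\xi)^{\frac12+\vartheta}$.
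\item[(c)] Move the parameter to $0$ inside $\{f=0\}$. The excess is as small as we like if the motion is slow.
\item[(d)] Rest at $\bar u$, then go linearly to $v(s_2)$ in unit time. The excess tends to $0$ along a sequence $s_2\to\infty$ with $v(s_2)\to\bar u$.
\end{enumerate}
Since $f(\xi)\leq\eps(s_1)$ we obtain, with $\beta=\frac12+\vartheta\in(\frac12,1]$,
\[\int_{s_1}^\infty\eps\,ds\leq C\eps(s_1)^\beta+Ce^{-cs_1}.\]

4. Let $G(s)=\int_s^\infty\eps+e^{-cs}$. As long as $v(s)\in\mathcal O$ we have $G\leq C(-G')^\beta$, and therefore
\[\|v_s\|_{L^2}\leq\sqrt{-2G'}\leq-CG'G^{-\frac1{2\beta}}.\]
Hence $\|v(s)-v(s_1)\|_{L^2}\leq CG(s_1)^{1-\frac1{2\beta}}$ until $v$ leaves $\mathcal O$. By interpolation with the $H^2$ bound, the $H^1$ distance is also small when $s_1$ is large. Let $s_1\to\infty$ along a sequence with $v(s_1)\to\bar u$. We find that $v$ eventually stays in $\mathcal O$ and converges to $\bar u$. So $\mathcal K=\{\bar u\}$, a contradiction.
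\end{proof}

\section{Existence of junctions}\label{S6}
\subsection{The equivariant case}
Assume H$_1$, and let $\sigma_0$ be the least distance between two distinct wells. The following fact is stated without proof in \cite{f}.

\begin{lemma}\label{adj}
$\sigma(a,\omega a)=\sigma_0$. In particular the pair $a,\omega a$ is strict.
\end{lemma}
\begin{proof}
Choose $j$ with $\sigma(a,\omega^ja)=\sigma_0$. This pair is strict. Let $\mathcal C$ be the closure of the image of a minimal connection for it. On $\mathcal C$ the function $\sigma(a,\cdot)$ is injective and equals $\sigma_0-\sigma(\cdot,\omega^ja)$. If $0\in\mathcal C$, then $\sigma(a,\omega a)\leq2\sigma(a,0)=\sigma_0$.

Otherwise lift $\mathcal C$ by the complex logarithm. The endpoints of the lift differ by a nonzero integer multiple of $2\pi\sqrt{-1}/N$. By Hopf's chord theorem \cite{h}, a plane continuum with a chord $z$ has a chord $z/l$ for every integer $l\geq1$. Hence $\mathcal C$ contains two points $p$ and $\omega p\neq p$. Let $t=\sigma(a,p)$ and $t'=\sigma(a,\omega p)$. Passing through $\omega p$ we get
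\[\sigma(\omega a,\omega^ja)\leq t+\sigma_0-t',\qquad\sigma(a,\omega^{j+1}a)\leq t'+\sigma_0-t.\]
As $t\neq t'$, one of the right sides is less than $\sigma_0$. Therefore $\omega^j=\omega^{\pm1}$.
\end{proof}

\begin{lemma}[{compare \cite[Section 3]{f}}]\label{circle}
If $v:\R\to\bar B_M$ satisfies $v(t+l)=\omega v(t)$, then $J_{(0,l)}(v)\geq\sigma_0-Ce^{-cl}$.
\end{lemma}
\begin{proof}
We may assume that $l$ is large and $J_{(0,l)}(v)\leq\sigma_0$. Let $d=\min_td(v(t),A)$, so that $d^2\leq C/l$. After a translation and a rotation, $|v(0)-a|=|v(l)-\omega a|=d$. Extend $v|_{(0,l)}$ by exponential tails to a map joining $a$ to $\omega a$, at a cost $Cd^2$. This gives $J_{(0,l)}(v)\geq\sigma_0-Cd^2$. Now apply \eqref{lay2} to the extension, with $t=l/4$. Since $W(v)\geq cd^2$ on $(0,l)$, we get $cd^2l\leq Cd^2+Ce^{-cl}$. Hence $d^2\leq Ce^{-cl}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
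1. Set $n=hN$. Let $u^R$, with $|u^R|\leq M$, minimize $J_{B_R}$ among all equivariant $H^1$ maps. Averaging test functions over the group shows that $u^R$ solves \eqref{eq}. The test map \eqref{test} of an equivariant cone with $n$ rays can be taken equivariant. So \eqref{UB} gives $J_{B_R}(u^R)\leq n\sigma_0R+C$. Lemma \ref{circle}, applied on each circle, gives $J_{B_R\setminus B_r}(u^R)\geq n\sigma_0(R-r)-C$. Along a sequence $R\to\infty$, the $u^R$ therefore converge in $C^2_{\rm loc}$ to an equivariant minimizer $U$ with
\[J_{B_r}(U)\leq n\sigma_0r+C,\qquad r>0.\]

2. The only constant equivariant map is $0$, and $W(0)>0$. So $U$ is not constant. A perturbation supported in a sector of opening $2\pi/n$ extends equivariantly, so Theorem \ref{T4} applies. The blow-down is an equivariant cone with $\Theta\leq n\sigma_0$. It must have exactly $n$ equally spaced rays, with $b_{i+1}=\omega b_i$. After a rotation of the variable $x$, it equals $a$ on $S$.

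3. By Lemma \ref{adj} and $m=2$, parts (ii) and (iii) of Theorem \ref{T4} hold. By equivariance the $y_i$ are all equal. Their sum is zero, so they vanish.
\end{proof}

\subsection{Minimizing cones}
Let $\chi$ be a minimizing cone with $n\geq3$ rays. Moving the vertex shows that $\sum\sigma_i\tau_i=0$. Hence every sector has opening less than $\pi$, and there are points $p_i$ with $p_{i+1}-p_i=\sigma_i\nu_i$. They are the vertices of a convex polygon with outer normals $\tau_i$, and $S_i=\{x:p_i\cdot x>p_l\cdot x\text{ for }l\neq i\}$. We use the polygons
\[\Omega_r=\{x:x\cdot\tau_i<r\text{ for all }i\},\]
whose vertices we write as $r\xi_i$, with $\xi_i\in S_i$. We fix $\kappa>0$ with $\bar B_{4\kappa}(\xi_i)\subset S_i$ for all $i$.

Call a partition $\psi$ \emph{simple on} $\partial\Omega_r$ if its inner trace on each side $[r\xi_i,r\xi_{i+1}]$ has exactly one jump, from $b_i$ to $b_{i+1}$. In that case extend $\psi|_{\Omega_r}$ by joining the $i$-th jump point to $R\tau_i$ with a segment, and by $\chi$ outside $\Omega_R$. The segments have length $R-r+o(1)$ as $R\to\infty$. So \eqref{strict} gives
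\begin{equation}\label{simple}
\mu_\psi(\Omega_r)\geq\Theta r+\eta\,\Ha(\Gamma_\psi^*\cap\Omega_r).
\end{equation}

\begin{lemma}\label{poly}
The $b_i$ are distinct, and the diagonals satisfy $|p_i-p_l|+\eta\leq\sigma(b_i,b_l)$, with $\eta\geq0$ as in \eqref{strict}. If $\chi$ is strictly minimizing, the pairs $b_i,b_{i+1}$ are strict.
\end{lemma}
\begin{proof}
1. Let $z$ be a unit normal to the diagonal $[p_i,p_l]$. Translate by $z$ the rays that belong to the sides lying in $\{(p-p_i)\cdot z\geq0\}$. For these rays $\sum\sigma_j\tau_j=|p_i-p_l|z$. Together with the other rays and the segment $[0,z]$, which separates $b_i$ from $b_l$, they bound a partition $\psi$. Explicitly, $\psi(x)=b_j$ where $p_j\cdot x-((p_j-p_i)\cdot z)^+$ is largest. For large $r$, $\psi$ is simple on $\partial\Omega_r$ and
\[\mu_\psi(\Omega_r)=\Theta r-|p_i-p_l|+\sigma(b_i,b_l).\]
By \eqref{simple}, $\sigma(b_i,b_l)>0$. So the values of $\chi$ are distinct. Consequently $\Gamma_\psi^*=[0,z]$, and \eqref{simple} gives the stated inequality.

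2. Suppose $\sigma_i=\sigma(b_i,b)+\sigma(b,b_{i+1})$ for a third well $b$. A thin lens of $b$ along a unit segment of the $i$-th ray then costs arbitrarily little. If $\eta>0$, both $\{b_i,b\}$ and $\{b,b_{i+1}\}$ must be pairs of $\chi$. Then $n=3$ and the triangle $p_1p_2p_3$ is degenerate, which is impossible.
\end{proof}

\begin{remark}\label{cal}\rm
The converse is the paired calibration of Lawlor and Morgan \cite{lm}. Let $\chi$ be a cone, and let $p:A\to\R^2$ satisfy $p(b_{i+1})-p(b_i)=\sigma_i\nu_i$, and $|p(a)-p(b)|+\eta\leq\sigma(a,b)$ for all other pairs of distinct wells. Then $\Div p(\psi)\leq\mu_\psi-\eta\Ha|_{\Gamma_\psi^*}$ for every partition, with equality for $\psi=\chi$. The divergence theorem gives \eqref{strict}. With Lemma \ref{poly}, this proves the criterion stated after Theorem \ref{T2}.
\end{remark}

\begin{lemma}\label{rigid}
Let $\chi$ be strictly minimizing. Let $\psi$ be a partition such that, for all large $r$, $\mu_\psi(\Omega_r)\leq\Theta r$ and $\psi=b_i$ on $B_{\kappa r}(r\xi_i)$ for all $i$. Then $\psi$ is a translate of $\chi$.
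\end{lemma}
\begin{proof}
1. For almost every large $r$, the jumps of $\psi$ along $\partial\Omega_r$ have total weight at least $\Theta$. Since the pairs are strict, the weight is at least $\Theta+c$ unless $\psi$ is simple on $\partial\Omega_r$. By slicing, the integral of this weight over $r<R$ is at most $\mu_\psi(\Omega_R)\leq\Theta R$. So $\psi$ is simple on $\partial\Omega_r$ for arbitrarily large $r$. By \eqref{simple}, $\Ha(\Gamma_\psi^*)=0$. In particular $\psi$ takes only the values $b_i$.

2. Set $p(b_i)=p_i$. On an interface between $b_i$ and $b_{i+1}$, with normal $\nu$ pointing to $b_{i+1}$, the measure $\Div p(\psi)$ has density $\sigma_i\,\nu_i\cdot\nu\leq\sigma_i$. Take $r$ as in Step 1. Since $p_i\cdot\tau_i=p_{i+1}\cdot\tau_i$, the flux of $p(\psi)$ through $\partial\Omega_r$ equals that of $p(\chi)$, which is $\Theta r\geq\mu_\psi(\Omega_r)$. Hence $\nu=\nu_i$ almost everywhere on these interfaces.

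3. The derivative of $p(\psi)$ thus has density $\sigma_i\nu_i\otimes\nu_i$, which is symmetric and nonnegative. So $p(\psi)$ is the gradient of a convex function, necessarily of the form $\max_i(p_i\cdot x+c_i)$. The set $\{\psi=b_i\}$ is then a convex polygonal region with recession cone $\bar S_i$. Its only possible outer normals are $\nu_i$ and $-\nu_{i-1}$, so it equals $z_i+S_i$ for some $z_i$. The half-lines $z_i+\R_+\tau_i$ and $z_{i+1}+\R_+\tau_i$ both coincide with the interface between $b_i$ and $b_{i+1}$. Hence all the $z_i$ are equal.
\end{proof}

\subsection{Junctions without symmetry}
\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{poly} the test map $u^\chi$ is defined. We take $\gamma$ so small that $u^\chi=b_i$ on $B_{4\kappa r}(r\xi_i)$ for large $r$. Let $u_j$ minimize $J_{B_j}$ among maps equal to $u^\chi$ outside $B_j$. It is continuous and $|u_j|\leq M$. There is $\kappa'\in(0,\frac12)$ such that, for large $j$, $|z|\leq\kappa'j$ and all $r>0$,
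\[u_j=b_i\quad\text{on }B_{2\kappa r}(z+r\xi_i)\setminus B_j.\]
Indeed, if this set is not empty then $r\geq cj$, and so $|z|\leq2\kappa r$ when $\kappa'$ is small. Lemma \ref{clear} is therefore available in these discs.

We call $(z,\rho)$ \emph{admissible} for $u_j$ if $|z|\leq\kappa'j$, $\rho\geq1$, and for every $r\geq\rho$
\begin{equation}\label{good}
|u_j-b_i|\leq\delta\quad\text{on }B_{\kappa r}(z+r\xi_i),\qquad i=1,\dots,n.
\end{equation}

1. If $(z,\rho)$ is admissible, then
\begin{equation}\label{sharp}
J_{z+\Omega_r}(u_j)\leq\Theta r+C,\qquad r\geq\rho,
\end{equation}
with $C$ independent of $j,z,\rho$. Indeed, Lemma \ref{clear} gives $|u_j(z+t\xi_i)-b_i|\leq Ce^{-ct}$ for $t\geq\rho$. By \eqref{1d} on the sides of $z+\Omega_t$, the energy in $z+(\Omega_R\setminus\Omega_r)$ is at least $\Theta(R-r)-C$. On the other hand, for large $R$, minimality, \eqref{UB} and $\sum\sigma_i\tau_i=0$ give
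\[J_{z+\Omega_R}(u_j)\leq\sum_i\sigma_i(R+z\cdot\tau_i)+C=\Theta R+C.\]

2. Let $(z_j,r_j)$ be admissible for $u_j$, with $r_j\to\infty$. By \eqref{sharp}, (B1) and Lemma \ref{rigid}, along a subsequence
\[u_j(z_j+r_j\cdot)\to\psi=\chi(\cdot-z)\quad\text{for some }z\in\R^2.\]
The limit $\mu\geq\mu_\psi$ of the rescaled energies satisfies $\mu(\Omega_r)\leq\Theta r=\mu_\psi(\Omega_r)$ for large $r$. So $\mu=\mu_\psi$; we say that the convergence is \emph{in energy}.

If moreover $(z_j,\rho_j)$ is admissible with $\rho_j/r_j\to0$, then $z=0$. In fact $\psi=b_i$ on $B_{\kappa r}(r\xi_i)$ for all $r>0$, so $\psi$ takes $n\geq3$ values in every neighborhood of $0$.

3. Conversely, let $|z_j|\leq\kappa'j$, $r_j\to\infty$, and $u_j(z_j+r_j\cdot)\to\chi$ in energy. Then the energy of $u_j$ in $B_{2\kappa r_j}(z_j+r_j\xi_i)$ is $o(r_j)$. By Lemma \ref{clear} (ii) and the $L^1$ convergence, \eqref{good} holds with $z=z_j$, $r=r_j$ for large $j$.

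4. The pair $(0,Cj)$ is admissible if $C$ is large. Any corresponding limit in Step 2 equals $\chi$ outside a disc, so it is $\chi$. Hence $u_j(r_j\cdot)\to\chi$ in energy whenever $r_j/j$ stays between two positive constants. By Step 3, for each $t>0$ the pair $(0,tj)$ is admissible for large $j$.

Let $(z_j,\rho_j)$ be an admissible pair for $u_j$ with the least possible $\rho_j$. It exists by continuity of $u_j$, and we have just seen that $\rho_j=o(j)$. Step 2 with $r_j=j$ gives $u_j(z_j+j\,\cdot)\to\chi$. Since also $u_j(j\,\cdot)\to\chi$, we have $z_j=o(j)$.

5. The $\rho_j$ are bounded. Otherwise, along a subsequence, $\rho_j\to\infty$ and $u_j(z_j+\rho_j\cdot)\to\chi(\cdot-z)$ in energy. Set $z_j'=z_j+\rho_jz=o(j)$. The pair $(z_j',\rho_j/2)$ is not admissible, so \eqref{good} fails for the center $z_j'$ and some $r_j\geq\rho_j/2$. Along a further subsequence, however, $u_j(z_j'+r_j\cdot)\to\chi$ in energy. If $r_j/\rho_j$ is bounded, this follows from the homogeneity of $\chi$. If $r_j/\rho_j\to\infty$, it follows from the last part of Step 2 and $|z_j'-z_j|=o(r_j)$. This contradicts Step 3.

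6. Since $z_j=o(j)$, a subsequence of $u_j(z_j+\cdot)$ converges in $C^2_{\rm loc}$ to a bounded entire minimizer $U$. By Step 5, $U$ satisfies \eqref{good} and \eqref{sharp} with $z=0$ for all large $r$. By Theorem \ref{T4} (i) its blow-down is a cone, and by Lemma \ref{rigid} this cone is $\chi$. Parts (ii) and (iii) of Theorem \ref{T4} give the remaining assertions.
\end{proof}

\section{A minimizing cone that is not a blow-down}\label{S7}
On each half-plane $\pm u_2\geq0$, \eqref{Wex} is a quartic potential with three wells at the vertices of an equilateral triangle. Such a potential has the explicit triple junction $\nabla\log\sum_ae^{a\cdot x}$. Junctions of this form appear in \cite{oins}; see also \cite{g3}, where the minimizers of a symmetric three-well system are classified. We claim no novelty for the three-well solution or its calibration. The point here is to reflect them across one side of the triangle.

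\begin{proof}[Proof of Theorem \ref{T3}]
1. The form $Q(X)=\frac12|X|^2+\frac13\det X$ is positive definite on $2\times2$ matrices. Define
\begin{gather*}
F(u)=\begin{pmatrix}1-u_1^2-|u_2|/\sqrt3&-u_1u_2\\-u_1u_2&\sqrt3|u_2|-u_2^2\end{pmatrix},\\
\Psi(u)=\frac13\begin{pmatrix}u_1(3-|u|^2)\\u_2\big(1-|u|^2+4|u_2|/\sqrt3\big)\end{pmatrix}.
\end{gather*}
Direct computation gives $W=Q(F)$ and $D\Psi=F+\frac13\operatorname{cof}F$. The zeros of $F$ are the four points of $A$. At each of them $W_{uu}(a)=4\,\mathrm{Id}$ and $\Psi(a)=\frac23a$. Since $W\in C^2$ has leading part $\frac12|u|^4$, H$_0$ holds. Expanding $Q$ we obtain, for every Lipschitz map $u$,
\begin{equation}\label{bog}
E(u)=Q\big(\nabla u-F(u)\big)+\Div\Psi(u)-\tfrac13\det\nabla u.
\end{equation}
The integrals of the last two terms depend only on boundary values. So a minimizer also minimizes $D_\Omega(u)=\int_\Omega Q(\nabla u-F(u))$ among Lipschitz maps with the same boundary values.

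2. For $\lambda>0$ let $U_\lambda=\nabla\log(\cosh x_1+\lambda\cosh\sqrt3x_2)$. Then
\begin{equation}\label{err}
\nabla U_\lambda-F(U_\lambda)=\frac{\lambda e^{-\sqrt3|x_2|}}{\cosh x_1+\lambda\cosh\sqrt3x_2}\begin{pmatrix}-1&0\\0&3\end{pmatrix},
\end{equation}
so $D_{\R^2}(U_\lambda)\leq C\lambda^2$. Both $U_\lambda-\chi$ and $\nabla U_\lambda$ decay exponentially with the distance from the rays. We have $b_{i+1}-b_i=2\nu_i$, and along the $i$-th ray $U_\lambda$ converges to a translate of
\[\bar u_i(y)=\tfrac12(b_i+b_{i+1})+\nu_i\tanh y,\qquad y=x\cdot\nu_i.\]
By \eqref{err} this limit solves $\nabla u=F(u)$.

3. For maps of one variable, \eqref{bog} gives $\sigma(a,b)\geq\frac23|a-b|\geq\frac43$ for distinct wells, and $J_\R(\bar u_i)=\frac43$. So $\sigma_i=\frac43$ and the pairs $b_i,b_{i+1}$ are strict. Remark \ref{cal}, with $p(a)=\frac23a$ and $\eta=0$, shows that $\chi$ is minimizing.

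By \eqref{bog} again, every minimal connection $q$ from $b_i$ to $b_{i+1}$ satisfies $q'\otimes\nu_i=F(q)$. As $F$ is symmetric, $q'$ is parallel to $\nu_i$. Thus $q$ moves on the line through $b_i$ and $b_{i+1}$, and it solves the same first order equation as $\bar u_i$. Hence it is a translate of $\bar u_i$.

4. Suppose that $u$ is a bounded minimizer with blow-down $\chi$. By Theorem \ref{T4} and Step 3, $u-\chi$ and $\nabla u$ decay exponentially with the distance from the rays, and $u$ converges along the $i$-th ray to a translate of $\bar u_i$.

Fix $\lambda$. On $\Omega_{2R}\setminus\Omega_R$ define $V_R$ by \eqref{test}, with $\bar u_i(y-\ell_i(s))$ in place of $\bar u_i(y)$. Here $\ell_i$ is affine, and equals the translation parameter of $U_\lambda$ at $s=R$ and that of $u$ at $s=2R$. Then $D_{\Omega_{2R}\setminus\Omega_R}(V_R)=O(1/R)$ and, by dominated convergence,
\[\|V_R-U_\lambda\|_{H^1(\Omega_{R+1}\setminus\Omega_R)}+\|V_R-u\|_{H^1(\Omega_{2R}\setminus\Omega_{2R-1})}\to0.\]
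Interpolate linearly in these two layers. The resulting map equals $U_\lambda$ in $\Omega_R$ and $u$ on $\partial\Omega_{2R}$. Since $F$ is locally Lipschitz, Step 1 gives $D_{\Omega_{2R}}(u)\leq C\lambda^2+o(1)$. Letting $R\to\infty$ and then $\lambda\to0$, we conclude that $\nabla u=F(u)$.

5. The second row of this system gives $|\nabla u_2|\leq C|u_2|$. By Gronwall's lemma $u_2$ cannot change sign. This is a contradiction, because $\chi$ takes both values $(0,\pm\sqrt3)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{af} N. D. Alikakos, G. Fusco, A maximum principle for systems with variational structure and an application to standing waves, J. Eur. Math. Soc. 17 (2015), 1547--1567.
\bibitem{afg} N. D. Alikakos, G. Fusco, Z. Geng, On the planar four-junction solution to a vector-valued Allen--Cahn system, arXiv:2611.20042.
\bibitem{afs} N. D. Alikakos, G. Fusco, P. Smyrnelis, \emph{Elliptic Systems of Phase Transition Type}, Birkh\"auser, 2018.
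\bibitem{ag1} N. D. Alikakos, Z. Geng, On the triple junction problem on the plane without symmetry hypotheses, arXiv:2210.17134.
\bibitem{ag2} N. D. Alikakos, Z. Geng, On the triple junction problem with general surface tension coefficients, arXiv:2304.13106.
\bibitem{b} S. Baldo, Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 67--90.
\bibitem{bm} E. Bierstone, P. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988), 5--42.
\bibitem{bgs} L. Bronsard, C. Gui, M. Schatzman, A three-layered minimizer in $\R^2$ for a variational problem with a symmetric three-well potential, Comm. Pure Appl. Math. 49 (1996), 677--715.
\bibitem{dkp} M. del Pino, M. Kowalczyk, F. Pacard, Moduli space theory for the Allen--Cahn equation in the plane, Trans. Amer. Math. Soc. 365 (2013), 721--766.
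\bibitem{f} G. Fusco, Minimizing under relaxed symmetry constraints: Triple and $N$-junctions, arXiv:2106.09448.
\bibitem{g1} Z. Geng, Uniqueness of the blow-down limit for triple junction problem, arXiv:2404.02859.
\bibitem{g2} Z. Geng, Rigidity results for a triple junction solution of Allen--Cahn system, arXiv:2412.02954.
\bibitem{g3} Z. Geng, Classification of minimizing solutions to a two-dimensional Allen--Cahn system, arXiv:2607.19671.
\bibitem{gui} C. Gui, Even symmetry of some entire solutions to the Allen--Cahn equation in two dimensions, arXiv:1102.4022.
\bibitem{hr} J. K. Hale, G. Raugel, Convergence in gradient-like systems with applications to PDE, Z. Angew. Math. Phys. 43 (1992), 63--124.
\bibitem{h} H. Hopf, \"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege, Comment. Math. Helv. 9 (1936), 303--319.
\bibitem{lm} G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. 166 (1994), 55--83.
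\bibitem{oins} H. Oda, K. Ito, M. Naganuma, N. Sakai, An exact solution of BPS domain wall junction, Phys. Lett. B 471 (1999), 140--148.
\bibitem{ss} \'E. Sandier, P. Sternberg, Allen--Cahn solutions with triple junction structure at infinity, arXiv:2305.13474.
\bibitem{s1} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983), 525--571.
\bibitem{s2} L. Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.
\end{thebibliography}
\end{document}
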